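\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmRel}{Theorem~\ref{thm-rel}}
\newtheorem*{corRel}{Corollary~\ref{cor-rel}}
\newtheorem*{thmMCG}{Theorem~\ref{thm-mcg}}
\newtheorem*{thmHard}{Theorem~\ref{thm-hard}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eval}{\mathsf{eval}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\height}{\mathsf{height}}
\newcommand{\least}{\mathsf{least}}
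\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\EXPTIME}{\textsc{EXPTIME}}
\newcommand{\emptyword}{\varepsilon}

\begin{document}

\title[Compressed word problems beyond hyperbolic groups]{Compressed word problems in relatively hyperbolic groups and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compressed word problem for a relatively hyperbolic group is solvable in polynomial time if and only if the same holds for its peripheral subgroups.
We also give a deterministic polynomial-time solution to the compressed word problem for every mapping class group, and so for every braid group.
Both results come from one algorithm for acylindrical actions.
Finally, we construct a lattice in a product of two trees whose compressed word problem is $\EXPTIME$--complete.
Thus these results do not extend to all biautomatic, CAT(0), or hierarchically hyperbolic groups.
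\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $G$ be a group with a finite symmetric generating set $\Sigma$.
A \emph{straight-line program} $\calG$ over $\Sigma$ is a grammar producing a single word $\eval(\calG)$, which may be exponentially longer than $\calG$.
The \emph{compressed word problem} for $G$ is to decide, from $\calG$, whether this word is trivial in $G$.

Lohrey~\cite{Loh06} solved this problem in polynomial time for free groups, and Schleimer~\cite{Schl08} did so for surface groups.
Holt, Lohrey, and Schleimer~\cite{HLS} then treated all hyperbolic groups.
Their main theorem computes, in polynomial time, a program for the shortlex representative of $\eval(\calG)$.

Holt and Rees~\cite{HR22} extended the solution of the compressed word problem to groups hyperbolic relative to free abelian subgroups.
As far as we know, this is the strongest earlier result in this direction.
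Their proof uses an automatic structure, and they leave open the case of virtually abelian peripheral subgroups.

\subsection{This paper}

Our first result removes all hypotheses on the peripheral subgroups.
Suppose that $G$ is hyperbolic relative to $P_1, \ldots, P_k$.
Let $\calA$ be the disjoint union of $\Sigma$ and the sets $P_i - \{1\}$.
We specify a letter from $P_i$ by a straight-line program over the generators of $P_i$.

\begin{thmRel}
There is a polynomial-time algorithm, with oracles for the compressed word problems of the $P_i$, that takes a straight-line program $\calG$ over $\Sigma$ and returns a straight-line program for a geodesic word over $\calA$ representing $\eval(\calG)$.
If the algorithm may also compare letters in a fixed total order on $\calA$, then it returns the shortlex least such word.
\end{thmRel}

The case $k = 0$ is the main theorem of~\cite{HLS}.

\begin{corRel}
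The compressed word problem for $G$ is solvable in polynomial time if and only if this holds for each $P_i$.
\end{corRel}

Most mapping class groups are not hyperbolic relative to any collection of proper subgroups.
Our second result covers them nonetheless.

\begin{thmMCG}
Let $S$ be a connected orientable surface of finite type.
Then the compressed word problem for $\Mod(S)$ is solvable in deterministic polynomial time.
\end{thmMCG}

Both theorems rest on Theorem~\ref{thm-acyl}.
It applies to a group acting acylindrically on a hyperbolic Cayley graph, which may be locally infinite, and it reduces the compressed word problem to the shortening of words of \emph{bounded} length.
No automatic structure is used.
Instead we build a word-difference machine for the particular input, and acylindricity bounds its size by a polynomial.
For mapping class groups, words of bounded length are handled by induction on subsurfaces.

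One would now like a single theorem for all groups of non-positive curvature: say for all biautomatic groups, all CAT(0) groups, or all hierarchically hyperbolic groups.
Each of these statements is false.

\begin{thmHard}
There is a group acting freely and cocompactly on a product of two locally finite trees whose compressed word problem is $\EXPTIME$--complete.
\end{thmHard}

Such a group is CAT(0), biautomatic~\cite{NR98}, and hierarchically hyperbolic~\cite{BHS17}.
Its free product with $\ZZ$ is acylindrically hyperbolic.
By the time hierarchy theorem, neither group has a polynomial-time compressed word problem.

Throughout, the group is fixed, and the degrees of our polynomials depend on it.
We make no claim when $S$ is part of the input.

\subsection{Applications}

The braid group $B_n$ is the mapping class group of a punctured disk.

\begin{corollary}
For each $n$, the compressed word problem for $B_n$ is solvable in deterministic polynomial time. \qed
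\end{corollary}

Finitely generated virtually nilpotent groups have polynomial-time compressed word problem~\cite[Chapter~4]{Loh14}.
So we obtain the case left open in~\cite{HR22}, and more.

\begin{corollary}
If $G$ is finitely generated and hyperbolic relative to virtually nilpotent subgroups, then its compressed word problem is solvable in polynomial time. \qed
\end{corollary}

This includes the fundamental groups of complete finite-volume manifolds of pinched negative curvature~\cite{Farb98}.
For every group $G$ covered by our positive results, the reduction of~\cite{Schl08} also solves the word problem of each finitely generated subgroup of $\Aut(G)$ in polynomial time.

\subsection{Related work}

\subsubsection{Upper bounds}
Braid groups are linear~\cite{Big01,Kra02}.
This gives a \emph{randomised} polynomial-time algorithm for their compressed word problem~\cite[Theorem~4.15]{Loh14}.
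For general mapping class groups we know of no earlier polynomial-time algorithm, even a randomised one.
Their uncompressed word problem is solvable in quasi-linear time, by work of Bell and Schleimer~\cite{BS25}.

\subsubsection{Lower bounds}
The compressed word problem is \textsc{PSPACE}--complete for Thompson's group $F$ and for the Grigorchuk group~\cite{BFLW}, and it is \textsc{EXPSPACE}--complete for a certain automaton group~\cite{WW}.
We know of no earlier biautomatic or CAT(0) group for which it was shown to be intractable.

\subsubsection{Sources of the methods}
The outer loop of our algorithm follows~\cite{Loh06,HLS}: work upwards through the program, and locate cancellation by binary search.
Lemma~\ref{lem-transducer} plays the part of the decorated variables of~\cite{HLS}.
Word-difference machines come from~\cite{ECHLPT}.
Lemma~\ref{lem-linear} is a known consequence of acylindricity; compare~\cite[Section~5.3]{DGO}.
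Lemma~\ref{lem-letter} is in the spirit of Farb's solution to the word problem~\cite{Farb98}.
Lemma~\ref{lem-nonnested} adapts an argument of Clay, Leininger, and Mangahas~\cite{CLM}.
The idea of computing with four-way deterministic tiles by first drawing a diagonal is due to Lukkarila~\cite{Luk09}; we draw the diagonal differently.

\section{General notation}

We write $\emptyword$ for the empty word and $\len(w)$ for the number of letters in a word $w$.
The prefix of $w$ of length $j$ is $w[:j]$, and $w[j:]$ is the rest of $w$.
Deleting the first $i$ letters of $w[:j]$ gives $w[i:j]$.
The \emph{shortlex order} compares words first by length and then lexicographically.
In this order, $u \leq u'$ and $v \leq v'$ imply $uv \leq u'v'$.

Suppose that a test, defined on $\{0, \ldots, n\}$, succeeds at $0$.
\emph{Binary search} uses $O(\log(n+2))$ tests to find a successful index that either equals $n$ or is followed by a failure.
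The test need not be monotone.

In a metric space, the \emph{Gromov product} is
\[
(x|y)_p = \tfrac12 \bigl( d(p,x) + d(p,y) - d(x,y) \bigr).
\]
We often use the identity $(x|y)_p + (p|y)_x = d(p,x)$.

Any finite amount of information about a fixed group may be built into an algorithm.

\section{Acylindrical actions}
\label{sec-geometry}

Let $H$ be a group and let $Z$ be a central subgroup.
(The subgroup $Z$ is needed only for boundary twists in Section~\ref{sec-mcg}.)
Let $\calA$ be a possibly infinite alphabet, closed under inversion, whose letters represent elements of $H$ and generate $H/Z$.
Let $\Gamma$ be the Cayley graph of $H/Z$ over $\calA$, with metric $d$.
We regard words as vertices of $\Gamma$, and write $|w| = d(1,w)$ and $(u|v) = (u|v)_1$.
We write $u =_H v$ for equality in $H$ and $u \equiv v$ for equality in $H/Z$.

In this section and in Section~\ref{sec-main} we make two assumptions.
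\begin{itemize}
\item
The graph $\Gamma$ is \emph{hyperbolic}.
We fix an integer $\delta \geq 1$ so that geodesic triangles are $\delta$--slim and so that, for all points $x,y,z,p$,
\begin{equation}
\label{eq-hyp}
(x|z)_p \geq \min \{ (x|y)_p, (y|z)_p \} - \delta.
\end{equation}
\item
The action is \emph{acylindrical}.
That is, for each $\rho$ there are $R$ and $N$ such that, for any two vertices at distance at least $R$, at most $N$ elements of $H/Z$ move both by at most $\rho$.
\end{itemize}

A word is \emph{reduced} if all of its factors of length at most $13\delta$ are geodesic in $\Gamma$.

\begin{lemma}
\label{lem-reduced}
If $w = uv$ is reduced then $\len(w) \leq 3|w|$ and $(u^{-1}|v) \leq 2\delta$.
\end{lemma}

\begin{proof}
The path labelled $w$ is a $12\delta$--local geodesic.
By~\cite[Theorem~III.H.1.13]{BH99} it lies within $2\delta$ of a geodesic joining its ends, and $|w| \geq \len(w)/2 - 2\delta$.
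The first fact bounds the Gromov product.
The second bounds the length when $\len(w) \geq 12\delta$, and shorter reduced words are geodesic.
\end{proof}

\begin{lemma}
\label{lem-linear}
There is an integer $C \geq 1$ with the following property.
Suppose that $\rho \geq 1$ is an integer, that $\alpha, \beta \in H/Z$, and that $|\alpha| \geq C\rho$.
Then at most $C\rho$ elements $e \in H/Z$ satisfy both $|e| \leq \rho$ and $|\alpha e \beta^{-1}| \leq \rho$.
\end{lemma}

\begin{proof}
Let the integers $R$ and $N$ be acylindricity constants for $4\delta$.
Fix one solution $e_0$.
For any solution $e$, the element $h = e e_0^{-1}$ moves both $1$ and $\alpha^{-1}$ by at most $2\rho$.
Let $\gamma$ be a geodesic joining these two points.
If $C$ is large, then $\gamma$ has vertices $p$ and $q$, at distance $R$, that are further than $2\rho + 2\delta$ from its ends.

Quadrilaterals are $2\delta$--slim, so $hp$ and $hq$ lie within $2\delta$ of vertices $p'$ and $q'$ of $\gamma$.
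Now $|p'|$ differs from $|p|$ by at most $2\rho + 2\delta$, and $d(p',q')$ differs from $R$ by at most $4\delta$.
So there are at most $(4\rho + 4\delta + 1)(16\delta + 2)$ possible pairs $(p',q')$.
If $h_1$ and $h_2$ give the same pair, then $h_1^{-1}h_2$ moves $p$ and $q$ by at most $4\delta$.
Thus each pair arises at most $N$ times.
\end{proof}

\begin{definition}
Suppose that $L$ is an integer and that $2\delta \leq D \leq L/100$.
A \emph{block} is a reduced word $a$ with $3L \leq \len(a) \leq 6L$.
A \emph{$D$--chain} is a sequence $u = a_1 \cdots a_m$ of blocks with $(a_i^{-1}|a_{i+1}) \leq D$ for $1 \leq i < m$.
Its \emph{vertices} are the points $x_i = a_1 \cdots a_i$, for $0 \leq i \leq m$.
\end{definition}

A block satisfies $L \leq |a| \leq 6L$.
Any reduced word of length at least $3L$ can be cut into blocks, and the result is a $2\delta$--chain.
Factors and inverses of $D$--chains are $D$--chains.
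We treat a chain as a word whose letters are blocks; thus $u[:i] = a_1 \cdots a_i$.

\begin{lemma}
\label{lem-chain}
Let $u$ and $v$ be $D$--chains with vertices $x_0, \ldots, x_m$ and $y_0, \ldots, y_n$.
Set $t = (x_m|y_n)$.
\begin{enumerate}
\item[(a)]
For $i < k$ we have $(1|x_{i+1})_{x_i} \leq D + \delta$ and $(1|x_k)_{x_i} \leq 2D$.
Hence $(x_i|x_k) \geq |x_i| - 2D$ and $0.9L \leq |x_{i+1}| - |x_i| \leq 6L$.
\item[(b)]
The product $(x_i|y_j)$ differs from $\min\{|x_i|, |y_j|, t\}$ by at most $3D$.
\item[(c)]
If $|x_i| \leq t$ then $d(x_i,y_j) \leq 4L$ for some $j$.
\item[(d)]
If $m \geq 1$ and $d(x_m,y_n) \leq 10L$, then there are indices $0 = j_0 \leq \cdots \leq j_m = n$ with $d(x_i, y_{j_i}) \leq 10L$ and $j_i - j_{i-1} \leq 30$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We prove the first bound by induction on $i$.
The bound for $i-1$ gives $(1|x_{i-1})_{x_i} \geq L - D - \delta$.
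Since $(x_{i-1}|x_{i+1})_{x_i} \leq D$, inequality~\eqref{eq-hyp} gives the bound for $i$.
The same argument, applied to the inverse of $u[:k]$, gives $(x_k|x_{i+1})_{x_i} \geq L - D - \delta$.
Using~\eqref{eq-hyp} again we find $(1|x_k)_{x_i} \leq D + 2\delta \leq 2D$.

(b) Applying~\eqref{eq-hyp} along $x_i, x_m, y_n, y_j$ gives the lower bound.
Applying it along $x_m, x_i, y_j, y_n$, and using $(x_i|y_j) \leq \min\{|x_i|,|y_j|\}$, gives the upper bound.

(c) Since $t \leq |y_n|$, some $|y_j|$ is within $3L$ of $|x_i|$.
By (b) we have $d(x_i,y_j) \leq 3L + 6D$.

(d) By induction on $m$, applied to prefixes of $u$ and $v$, it suffices to find $j = j_{m-1}$.
If $m = 1$ take $j = 0$.
If $m > 1$ and $|x_{m-1}| \leq t$, use (c).
Otherwise take $j = n$; then (a) and (b) give
\[
d(x_{m-1},y_n) \leq |x_{m-1}| + |y_n| - 2t + 6D \leq d(x_m,y_n) - 0.9L + 6D \leq 10L.
\]
In each case $|y_n| - |y_j| \leq 26L$, so $n - j \leq 30$.
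\end{proof}

\section{Compressed words and transducers}
\label{sec-slp}

\subsection{Straight-line programs}

A \emph{straight-line program} $\calG$ is a finite list of variables, each defined to be a word in terminal letters and earlier variables.
Repeated substitution turns a variable $A$ into a word $\eval(A)$ of terminal letters.
The output $\eval(\calG)$ is the value of the last variable.
Unless the output is empty, we may put $\calG$ in \emph{Chomsky normal form}, where all definitions have the form $A = a$ or $A = BC$.
Letters have \emph{height} zero, and the height of a variable is one more than the greatest height in its definition.
We write $\height(\calG)$ for the greatest height of a variable.

The following tasks take polynomial time, even when the alphabet is part of the input; see~\cite[Chapter~3]{Loh14}.
\begin{itemize}
\item
Compute the length of the output, its set of two-letter factors, or a program for a specified factor or for the inverse.
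\item
Decide whether two programs have the same output (Plandowski~\cite{Pla94}; independently Hirshfeld--Jerrum--Moller and Mehlhorn--Sundar--Uhrig).
With binary search, this also compares outputs in the shortlex order.
\item
Convert a \emph{cut program}, whose definitions may use expressions $B[i:j]$ with binary indices, into a straight-line program (Hagenah~\cite{Hag00}).
\end{itemize}

\subsection{Transducers}

For us, a \emph{transducer} is a finite directed graph whose vertices are called \emph{states}.
Each edge carries an input letter, an output word, and a \emph{weight} in an abelian group $Z$.
A \emph{run} is a directed path.
Its input, output, and weight are the products of those of its edges.

\begin{lemma}
\label{lem-transducer}
There is a polynomial-time algorithm that takes a transducer, states $s$ and $t$, and a program $\calG$, and decides whether some run from $s$ to $t$ has input $\eval(\calG)$.
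If so, it finds a program for the shortlex least output of such a run.
With polynomially many multiplications in $Z$, it also finds the weight of one run giving this output.
\end{lemma}

\begin{proof}
We may assume that $\calG$ is in Chomsky normal form.
Whenever there is a run from a state $p$ to a state $q$ with input $\eval(A)$, we create a variable $A_{p,q}$ for the least output.
If $A = a$ we inspect the edges.
If $A = BC$, then the least output is the least of the words $\eval(B_{p,r})\eval(C_{r,q})$, because the shortlex order respects concatenation.
We find a best state $r$ by comparing programs, set $A_{p,q} = B_{p,r}C_{r,q}$, and multiply the two weights.
\end{proof}

\section{The compressed word problem for acylindrical actions}
\label{sec-main}

\subsection{Local oracles}

We return to the setting of Section~\ref{sec-geometry}.
Our algorithms handle letters of $\calA$, and elements of $Z$, only through \emph{names}: that is, pointers to data kept by an oracle.
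One element may have many names.

\begin{definition}
A \emph{local oracle} performs the following operations on names.
It inverts letters, and it carries out the group operations of $Z$.
Given a word $w$ of length at most $13\delta$, it returns a geodesic word $w'$ and an element $z \in Z$ with $w =_H w'z$.
\end{definition}

In this section all algorithms have a local oracle, and each call counts as one step.
Given an explicit word $w$, we may replace non-geodesic factors of length at most $13\delta$ until none remain.
In polynomial time this gives a reduced word $w'$ and $z \in Z$ with $w =_H w'z$.
We call this \emph{reducing} $w$.
By Lemma~\ref{lem-reduced}, it decides whether $w \equiv 1$.

\subsection{Comparing chains}

Suppose that $\Lambda$ is a finite list of explicit blocks, regarded as an ordered alphabet.
Suppose that $\Omega$ is a set of pairs $(a,b) \in \Lambda^2$, each with $(a^{-1}|b) \leq D$.
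A word over $\Lambda$ is \emph{admissible} if its pairs of adjacent blocks all lie in $\Omega$.
So admissible words are $D$--chains.
The integer $L$ is always given in unary.

\begin{lemma}
\label{lem-machine}
Given $L$, $\Lambda$, and $\Omega$, we can build in polynomial time a set $E$ of pairwise $\equiv$--inequivalent reduced words of length at most $30L$, with $\emptyword \in E$, and a transducer with states $E \times (\Lambda \cup \{\emptyword\})$.
The runs starting at $(\emptyword,\emptyword)$ have the following properties.
\begin{enumerate}
\item[(i)]
Suppose that a run has input $u$, output $w$, and weight $z$, and ends at a state $(e,b)$.
Then $w$ is admissible and $w =_H uez$.
\item[(ii)]
Suppose that $u \neq \emptyword$ and $w$ are admissible, and that $d(u,w) \leq 10L$.
Then some run has input $u$ and output $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $c = 34C$, with $C$ as in Lemma~\ref{lem-linear}.
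This is a constant, independent of $L$ and $\Lambda$.
We \emph{test} a reduced word $e$ as follows.
For every admissible $\alpha$ with at most $c$ blocks, and every word $\beta$ over $\Lambda$ with at most $30c$ blocks, we reduce $\alpha e \beta^{-1}$ to a word $f$.
The word $e$ \emph{passes} if $\len(e) \leq 30L$ and, for some $\alpha$ and $\beta$, either
\begin{itemize}
\item $f$ is empty, or
\item $\alpha$ has exactly $c$ blocks and $\len(f) \leq 30L$.
\end{itemize}
There are polynomially many pairs $(\alpha,\beta)$, so the test takes polynomial time.
If $\alpha$ has $c$ blocks then $|\alpha| \geq 0.9cL \geq 30CL$.
So, by Lemma~\ref{lem-linear}, each pair admits at most $30CL + 1$ elements of $H/Z$.
Thus the words that pass represent only polynomially many elements of $H/Z$.

Begin with $E = \{\emptyword\}$.
For each $e \in E$, each $a \in \Lambda$, and each word $\beta$ with at most $30$ blocks, reduce $a^{-1}e\beta$.
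If the result is equivalent to no member of $E$, and passes the test, then add it to $E$.
Continue until every triple has been treated.
By the previous paragraph this takes polynomial time.

Whenever $a^{-1}e\beta \equiv e'$ for such a triple and some $e' \in E$, we compute $z \in Z$ with $e\beta =_H ae'z$.
For each $b \in \Lambda \cup \{\emptyword\}$ with $b\beta$ admissible, we add an edge from $(e,b)$ to $(e',b')$ with input $a$, output $\beta$, and weight $z$.
Here $b'$ is the last block of $b\beta$, or $\emptyword$ if there is none.
Property (i) follows by induction along the run.

For (ii), take the indices $j_i$ given by Lemma~\ref{lem-chain}(d) for $u$ and $w$.
Set $e_i = u[:i]^{-1}w[:j_i]$, so that $e_0 \equiv 1$ and $|e_i| \leq 10L$.
Put $k = \max\{0, i-c\}$, $\alpha = u[k:i]$, and $\beta = w[j_k:j_i]$.
Then $\alpha e_i \beta^{-1} \equiv e_k$.
By Lemma~\ref{lem-reduced}, every reduced word equivalent to $e_i$ passes the test.
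By induction on $i$, each $e_i$ is equivalent to a member of $E$.
These members give the required run.
\end{proof}

We use the transducer to find where two compressed chains diverge.

\begin{lemma}
\label{lem-compare}
There is a polynomial-time algorithm that takes $L$, a list $\Lambda$ of blocks, and programs over $\Lambda$ for two $D$--chains $u$ and $v$.
It returns indices $i$ and $j$, an explicit word $e$, and $z \in Z$ such that
\[
u[:i]^{-1}v[:j] =_H ez, \qquad \len(e) \leq 30L, \qquad |u[:i]| \geq (u|v) - 6L.
\]
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem-chain}.
Let $\Omega$ be the set of pairs of adjacent blocks occurring in $u$ or $v$, and apply Lemma~\ref{lem-machine}.
All runs below start at $(\emptyword,\emptyword)$.
For an admissible input $p$, let $\least(p,e)$ be the shortlex least output of a run ending at a state $(e,b)$, with $b$ arbitrary, if there is such a run.
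Let $\ell(p)$ be the least number of blocks in any output for $p$; note that $p$ itself is an output.
Lemma~\ref{lem-transducer} computes these from a program for $p$.

\medskip
\noindent\emph{Step 1.}
We claim that if $p$ and $q$ are admissible, with
\begin{equation}
\label{eq-behind}
(p|q) \geq |q| - 5L \quad \mbox{and} \quad |p| \geq |q| + 50L,
\end{equation}
then $\ell(q) < \ell(p)$.
Let $w$ be an output for $p$ with $\ell(p)$ blocks.
As $d(p,w) \leq 30L$ we have $|w| \geq (w|p) \geq |q| + 20L$.
In particular $w$ is non-empty, which settles the case $q = \emptyword$.
Set $s = (w|q)$; then $|q| - 5L - \delta \leq s \leq |q|$.
Choose a prefix $w' = w[:k]$ with $|w'|$ within $3L$ of $s$.
It is a proper prefix.
Lemma~\ref{lem-chain}(b) gives
\[
d(w',q) \leq (|q| - s) + 3L + 6D \leq 10L.
\]
So $w'$ is an output for $q$, and the claim follows.

\medskip
\noindent\emph{Step 2.}
Given $i$, apply binary search to the test $\ell(v[:k]) \leq \ell(u[:i])$, for $0 \leq k \leq n$.
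Call the resulting index $j^*$.
We claim that if $d(x_i,y_j) \leq 4L$ then $|j - j^*| \leq 60$.

Indeed, $(x_i|y_j) \geq \max\{|x_i|,|y_j|\} - 4L$.
Combine this with Lemma~\ref{lem-chain}(a) and~\eqref{eq-hyp}.
For $k \geq j + 60$ we find that~\eqref{eq-behind} holds with $p = v[:k]$ and $q = u[:i]$, so the test fails.
For $k \leq j - 60$ it holds with $p = u[:i]$ and $q = v[:k]$, so the test succeeds.
The claim follows.

\medskip
\noindent\emph{Step 3.}
Call $i \geq 1$ \emph{good} if, for some $j$ within $60$ of $j^*$ and some $e \in E$, the words $\least(u[:i],e)$ and $\least(v[:j],\emptyword)$ exist and are identical.
We can check this in polynomial time.
If it holds, then Lemma~\ref{lem-machine}(i) and the two weights give $z$ with $u[:i]^{-1}v[:j] =_H ez$.
We also call $i = 0$ good, with $j = 0$ and $e = \emptyword$.

Suppose that $i \geq 1$ and $|x_i| \leq t$.
By Lemma~\ref{lem-chain}(c) and Step~2, some $j$ within $60$ of $j^*$ has $d(x_i,y_j) \leq 4L$.
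Let $w$ be the shortlex least admissible word with $w \equiv y_j$.
By Lemma~\ref{lem-machine}(ii), it is the output of a run with input $u[:i]$, ending at some state $(e,b)$.
By Lemma~\ref{lem-machine}(i), every output competing for $\least(u[:i],e)$ is admissible and equivalent to $y_j$.
So $w = \least(u[:i],e)$.
For the same reasons, or trivially if $j = 0$, we have $w = \least(v[:j],\emptyword)$.
Thus $i$ is good.

Binary search now finds a good $i$ such that either $i = m$ or $i+1$ is not good.
In the first case $|x_i| \geq t$.
In the second $|x_{i+1}| > t$, so $|x_i| \geq t - 6L$.
\end{proof}

\subsection{Solving the compressed word problem}

Call a reduced word \emph{short} if its length is less than $3L$.

\begin{proposition}
\label{prop-chain}
There is a polynomial-time algorithm that takes a program $\calG$ over $\calA$, in Chomsky normal form, and an integer $L \geq 200\delta\,\height(\calG)$.
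It finds $w$ and $z \in Z$ with $\eval(\calG) =_H wz$.
Here $w$ is either an explicit short word or a non-empty $(L/100)$--chain, given by a list of blocks and a program over that list.
\end{proposition}

\begin{proof}
We treat the variables in order.
For each variable $A$ we find $w_A$ and $z_A \in Z$ with $\eval(A) =_H w_Az_A$, where $w_A$ is short or is a non-empty $2\delta\,\height(A)$--chain.
The chains and their inverses are recorded in a single cut program.
When a straight-line program is needed we convert a copy of this, and discard the copy afterwards.

If $A$ is defined to be a letter, we reduce it.
Suppose that $A = BC$.
Set $u = w_B^{-1}$, $v = w_C$, and $D = 2\delta(\height(A) - 1)$.
We choose factorisations $u = u'u''$ and $v = v'v''$ as follows.
\begin{itemize}
\item
If both words are chains, take $i$ and $j$ from Lemma~\ref{lem-compare}.
Let $u'$ consist of the first $i + 50$ blocks of $u$, or all of $u$ if it has fewer.
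Define $v'$ in the same way from $j + 50$.
\item
Otherwise, the chosen prefix of a short word is the whole word.
The chosen prefix of a chain is its first $50$ blocks, or the whole chain if it has fewer.
\end{itemize}
In either case we know $(u')^{-1}v'$ as the product of an explicit word of length at most $630L$ and an element of $Z$.
Reducing gives $(u')^{-1}v' =_H fz$, with $f$ reduced.
We set
\[
w_A = (u'')^{-1} \cdot f \cdot v'' \quad \mbox{and} \quad z_A = z_Bz_Cz,
\]
where $f$ is cut into blocks unless it is short.

We must check that $w_A$ has the required form.
This is clear if $u''$ and $v''$ are empty.
Let $x$ and $y$ be the endpoints of $u'$ and $v'$.
Suppose that $v''$ is non-empty.
In the first case $|y| \geq (u|v) - 36L + 45L$, while $(x|y) \leq (u|v) + 3D$.
In the second case $|y| \geq 45L$, while $(x|y) \leq |x| \leq 3L$.
So in both cases
\[
(1|x)_y = |y| - (x|y) \geq 8L.
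\]
In particular $f$ is not short.
Let $y^-$ be the start of the last block of the path $f$ from $x$ to $y$.
Let $y^+$ be the vertex of $v$ following $y$.
Lemma~\ref{lem-reduced} gives $(x|y^-)_y \geq L - 2\delta$, so $(1|y^-)_y \geq L - 3\delta$.
Lemma~\ref{lem-chain}(a) gives $(1|y^+)_y \leq D + \delta$.
Now~\eqref{eq-hyp} forces $(y^-|y^+)_y \leq D + 2\delta$.
The same argument applies at $x$ if $u''$ is non-empty.
So $w_A$ is a $(D + 2\delta)$--chain, as required.

Each variable contributes at most $210$ new blocks, their inverses, and a bounded number of symbols to the cut program.
So all data have polynomial size.
\end{proof}

\begin{theorem}
\label{thm-acyl}
Suppose that $\Gamma$ is hyperbolic and that $H/Z$ acts on it acylindrically.
There is a polynomial-time algorithm, with a local oracle, that takes a program $\calG$ over $\calA$ and returns a program $\calH$ over $\calA$ and $z \in Z$ such that
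\[
\eval(\calG) =_H \eval(\calH)z \quad \mbox{and} \quad \len(\eval(\calH)) \leq 7\,|\eval(\calG)|.
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop-chain} with $L = 200\delta\,\height(\calG)$.
For a short word, use Lemma~\ref{lem-reduced}.
A chain $w$ with $m$ blocks has at most $6Lm$ letters, and $|w| \geq 0.9Lm$.
\end{proof}

\section{Relatively hyperbolic groups}

Let $G$ be generated by a finite symmetric set $\Sigma$, with word metric $d_\Sigma$.
Suppose that $G$ is hyperbolic relative to $P_1, \ldots, P_k$, in the sense of~\cite{Osin06}.
The $P_i$ are then finitely generated.
We take $H = G$, $Z = 1$, and $\calA = \Sigma \sqcup \bigsqcup_i (P_i - \{1\})$.
An edge of $\Gamma$ labelled from $P_i - \{1\}$ is \emph{peripheral of type $i$}.
Two edges of type $i$ are \emph{connected} if they lie in the same left coset of $P_i$.
We need three results of Osin.
\begin{enumerate}
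\item[(R1)]
The graph $\Gamma$ is hyperbolic~\cite{Osin06}, and the action is acylindrical~\cite[Proposition~5.2]{Osin16}.
\item[(R2)]
There is a constant $M$ with the following property.
If a peripheral edge in a closed path of length $n$ is connected to no other edge of that path, then its ends are at $d_\Sigma$--distance at most $Mn$.
This is~\cite[Lemma~2.27]{Osin06} together with the linear relative isoperimetric inequality.
\item[(R3)]
There is a constant $\nu$ such that each vertex on a side of a geodesic triangle in $\Gamma$ is within $d_\Sigma$--distance $\nu$ of a vertex on another side~\cite[Theorem~3.26]{Osin06}.
\end{enumerate}

For each $i$ we keep one growing straight-line program over the generators of $P_i$, with every variable stored alongside its inverse.
A name for an element of $P_i$ is a variable of this program.
A multiplication adds two variables.
An equality test is one instance of the compressed word problem for $P_i$.
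So polynomially many such \emph{peripheral operations} give instances of polynomial size.

\begin{lemma}
\label{lem-letter}
Given a word over $\calA$ of bounded length, boundedly many peripheral operations decide whether it is trivial in $G$, and find all letters equal to it in $G$.
\end{lemma}

\begin{proof}
Write the word as $w = \sigma_0h_1\sigma_1 \cdots h_m\sigma_m$, where the $h_l$ are peripheral and the $\sigma_l$ are words over $\Sigma$.
We may regard the $\sigma_l$ and the types of the $h_l$ as fixed.
We induct on $m$; if $m = 0$ the answer is fixed.

If $h_l$ and $h_{l+1}$ have type $i$, and $\sigma_l \in P_i$, then we merge $h_l\sigma_lh_{l+1}$ into one element of $P_i$.
If some $h_l$ is among the finitely many elements of $\Sigma$--length at most $M(\len(w)+1)$, then we replace it by a fixed word over $\Sigma$.
Either move reduces $m$.
Suppose that neither applies.

Then no two of the edges $h_l$ are connected.
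For, take a connected pair $h_l, h_{l'}$ with $l' - l > 0$ minimal.
They are not consecutive.
Close up the path strictly between them, using at most one edge of their coset.
By minimality, $h_{l+1}$ is connected to no other edge of this closed path.
This contradicts (R2).

By (R2) again, $w$ is non-trivial, and if $w$ equals a letter $a$ then each $h_l$ is connected to the edge $a$.
This happens exactly when $m = 1$ and $\sigma_0, \sigma_1 \in P_i$, where $i$ is the type of $h_1$.
In that case we compute $a = \sigma_0h_1\sigma_1$ in $P_i$.
\end{proof}

\begin{lemma}
\label{lem-explicit}
A call to a local oracle can be answered by boundedly many peripheral operations.
Moreover, a geodesic for any explicit word over $\calA$ can be found in polynomial time, using peripheral operations.
If letters can be compared, we can find the shortlex least one.
\end{lemma}

\begin{proof}
We add one letter at a time.
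Suppose that $w$ is geodesic and $a$ is a letter.
By (R3), every vertex of every geodesic from $1$ to $wa$ lies within $d_\Sigma$--distance $\nu$ of a vertex of the path $wa$.
This gives $O(\len(w)+1)$ candidate vertices.
Once we know all equalities and edges between candidates, a shortest path computation finishes the step.

For words of bounded length, Lemma~\ref{lem-letter} supplies this information.
That gives the local oracle.
In general, we use the oracle to reduce the word joining two candidates.
If the result has more than three letters then the candidates are neither equal nor adjacent.
Otherwise Lemma~\ref{lem-letter} applies.
\end{proof}

\begin{theorem}
\label{thm-rel}
There is a polynomial-time algorithm, with oracles for the compressed word problems of the $P_i$, that takes a straight-line program $\calG$ over $\Sigma$ and returns a straight-line program for a geodesic word over $\calA$ representing $\eval(\calG)$.
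If the algorithm may also compare letters in a fixed total order on $\calA$, then it returns the shortlex least such word.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop-chain}, taking the least permitted $L$ with $L \geq 10\nu$.
If the result is short, use Lemma~\ref{lem-explicit}.
Otherwise it is a $D$--chain $a_1 \cdots a_m$, with $D = L/100$ and with vertices $x_i$.
For each block $a$ in the list, compute a geodesic for $a$ and cut it, as evenly as possible, into two words $a'a''$.
Let $B$ be the $d_\Sigma$--ball of radius $2\nu$ about the identity.

Let $\gamma$ be any geodesic from $1$ to $x_m$.
The distance from $x_i$ to $\gamma$ is at most $(1|x_m)_{x_i} + 2\delta \leq 3D$.
Choose nearest vertices $x_i'$ on $\gamma$.
By Lemma~\ref{lem-chain}(a) they occur in order.
Apply (R3) twice to the geodesic quadrilateral with corners $x_{i-1}, x_i, x_i', x_{i-1}'$ and first side $a_i'a_i''$.
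The point $x_{i-1}a_i'$ is at distance at least $L/2 - 1 - 3D > 2\nu$ from the two short sides.
As $d \leq d_\Sigma$, there is $b_i \in B$ such that $x_{i-1}a_i'b_i$ lies on $\gamma$ between $x_{i-1}'$ and $x_i'$.

Build a transducer with a start state, a final state, and a state $(a,b)$ for each block $a$ and each $b \in B$.
Its edges are as follows.
\begin{itemize}
\item From the start state to $(a,b)$: input $a$, output a geodesic for $a'b$.
\item From $(a,b)$ to $(c,f)$: input $c$, output a geodesic for $b^{-1}a''c'f$.
\item From $(a,b)$ to the final state: input an end marker $\#$, output a geodesic for $b^{-1}a''$.
\end{itemize}
Consider the runs from the start state to the final state with input $a_1 \cdots a_m\#$.
All of their outputs represent $x_m$.
The run through the states $(a_i,b_i)$ has output of the same length as $\gamma$.
So Lemma~\ref{lem-transducer} gives a program for a geodesic.

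If letters can be compared, we use shortlex least geodesics on the edges, identify names of equal letters, and order the output alphabet as in $\calA$.
Then the output of the run through the $(a_i,b_i)$ is no greater than the label of $\gamma$.
As $\gamma$ was arbitrary, the least output is the shortlex least word.
\end{proof}

\begin{corollary}
\label{cor-rel}
The compressed word problem for $G$ is solvable in polynomial time if and only if this holds for each $P_i$.
\end{corollary}

\begin{proof}
A geodesic word is trivial exactly when it is empty.
Conversely, substituting words over $\Sigma$ for the generators of $P_i$ reduces the problem for $P_i$ to that for $G$.
\end{proof}

\section{Mapping class groups}
\label{sec-mcg}

This section proves the following.

\begin{theorem}
\label{thm-mcg}
Let $S$ be a connected orientable surface of finite type.
Then the compressed word problem for $\Mod(S)$ is solvable in deterministic polynomial time.
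\end{theorem}

Mapping classes preserve orientation, fix the boundary pointwise, and may permute punctures; see~\cite{FM12}.
A surface of genus $g$, with $n$ punctures and boundary components in all, has \emph{complexity} $\xi = 3g - 3 + n$.
Gluing a one-holed surface of genus two to each boundary component embeds $\Mod(S)$ in the mapping class group of a surface without boundary; see~\cite[Theorem~3.18]{FM12}.
If $S$ has no boundary and $\xi(S) \leq 1$, then $\Mod(S)$ is virtually free, hence hyperbolic.
So we assume that $S$ has no boundary and that $\xi(S) \geq 2$.
Set $G = \Mod(S)$.

\subsection{Subsurfaces}

A \emph{domain} is an isotopy class of connected subsurfaces $W \subseteq S$ with essential boundary, such that $W$ is an annulus or $\xi(W) \geq 1$.
We allow $W = S$, and we give annuli complexity zero.
Write $V \subseteq W$ if $V$ can be isotoped into $W$, and $V \perp W$ if the two can be made disjoint.
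An annulus about a component of $\partial W$ satisfies both relations.
If $V \subseteq W$ and $V \neq W$ then $\xi(V) < \xi(W)$.

Let $G_W \leq G$ be the subgroup of classes supported in $W$.
If $V \subseteq W$ then $G_V \leq G_W$.
If $V \perp W$ then $G_V$ fixes $W$ and commutes with $G_W$.

A set of curves \emph{cuts} $V$ if one of them cannot be isotoped off $V$.
Thus
\begin{equation}
\label{eq-tri}
\mbox{if $\partial W$ does not cut $V$, then $V \subseteq W$ or $V \perp W$.}
\end{equation}
Let $\calC(V)$ be the curve graph of $V$ and let $\pi_V$ be subsurface projection, with the usual conventions for annuli~\cite[Section~2]{MM00}.
For sets of curves $\alpha$ and $\beta$ cutting $V$, let $d_V(\alpha,\beta)$ be the diameter of $\pi_V(\alpha) \cup \pi_V(\beta)$.
This satisfies the triangle inequality and is $G$--equivariant.
It is bounded, independently of $V$, in terms of the intersection numbers of the curves involved.
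Fix a finite set $\mu$ of curves that fills $S$.
For $x,y \in G$ we abbreviate $d_V(x\mu,y\mu)$ to $d_V(x,y)$.

Suppose that $W$ is not an annulus.
Let $Z_W$ be the central subgroup of $G_W$ generated by the twists about the components of $\partial W$.
Then $G_W/Z_W$ has finite index in the mapping class group of the interior of $W$~\cite[Section~3.6]{FM12}.
The graph $\calC(W)$ is hyperbolic, by Masur and Minsky~\cite{MM99}.
The action of $G_W/Z_W$ on it is acylindrical, by Bowditch~\cite{Bow08}.
(If $\xi(W) = 1$ then $\calC(W)$ is the Farey graph, where both facts are elementary.)

Let $\calV_W$ be a set of representatives for the finitely many $G_W$--orbits of domains properly contained in $W$.
It includes the boundary annuli.
Let $\calA_W$ be the disjoint union of a finite symmetric generating set of $G_W$ and the subgroups $G_V$, for $V \in \calV_W$.
Each of these subgroups fixes a vertex of $\calC(W)$.
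Conversely, modulo $Z_W$, a vertex stabiliser is virtually a product of at most three of their conjugates.
So the Cayley graph of $G_W/Z_W$ over $\calA_W$ is equivariantly quasi-isometric to $\calC(W)$; compare~\cite[Section~7]{MM99}.
Thus $(G_W, Z_W, \calA_W)$ satisfies the assumptions of Section~\ref{sec-geometry}.
We write $|h|_W$ for length in this Cayley graph.

If $W$ is an annulus then $G_W$ is generated by a left twist $T$.
We set $\calA_W = \{T^{\pm1}\}$, $Z_W = 1$, and $|T^n|_W = |n|$.
For each domain $W$, annular or not, and for $h \in G_W$, we have
\begin{equation}
\label{eq-proper}
d_W(1,h) \to \infty \quad \mbox{as} \quad |h|_W \to \infty.
\end{equation}

\begin{lemma}
\label{lem-bounded}
For each domain $W$ there is a constant $K_W$ such that
\begin{enumerate}
\item[(a)] $d_V(\mu,\partial W) \leq K_W$ whenever $\partial W$ cuts $V$, and
\item[(b)] $d_V(1,h) \leq K_W$ whenever $h \in G_W$ and $V \not\subseteq W$.
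\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the bound by intersection numbers.
For (b), if $\partial W$ cuts $V$ then $d_V(1,h) \leq d_V(\mu,\partial W) + d_{h^{-1}V}(\partial W,\mu)$, and (a) applies.
Otherwise $V \perp W$, so $hV = V$.
If $V$ is not an annulus then $h$ acts trivially on $\calC(V)$, so $\pi_V(h\mu) = \pi_V(\mu)$.
If $V$ is an annulus then its core is not isotopic into $W$.
So some curve $\gamma$ in the complement of $W$ crosses the core.
Twisting $\gamma$ about the core, we may assume that $d_V(\mu,\gamma)$ is bounded independently of $V$.
Since $h$ fixes $\gamma$, we have $d_V(1,h) \leq 2d_V(\mu,\gamma)$.
\end{proof}

We enlarge each $K_W$ so that it also bounds $d_V(\alpha,\beta)$ whenever $\alpha \cup \beta$ is a multicurve.

\subsection{Products of long elements}

\begin{definition}
A sequence $(W_1, \ldots, W_m)$ of domains is \emph{redundant} if there are $i \neq j$ such that $W_i \subseteq W_j$ and such that $W_l \perp W_i$ for all $l$ strictly between $i$ and $j$.
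Otherwise it is \emph{irredundant}.
\end{definition}

\begin{lemma}
\label{lem-nonnested}
Suppose that $(W_1, \ldots, W_m)$ is irredundant and that $K \geq K_{W_i}$ for all $i$.
Suppose that $h_i \in G_{W_i}$ and $d_{W_i}(1,h_i) > (m+3)K$ for all $i$.
Set $x_i = h_1 \cdots h_i$ and $V_i = x_{i-1}W_i = x_iW_i$.
Then $V_i \not\subseteq V_j$ whenever $i \neq j$.
\end{lemma}

\begin{proof}
Suppose that $V_i \subseteq V_j$, with $|i - j| > 0$ minimal.
Passing to the inverse of the product if necessary, we may assume that $i < j$.
Suppose that $i < l < j$.
By minimality, $V_l \not\subseteq V_k$ for all $k \neq l$ with $i \leq k \leq j$.
For these $k$, Lemma~\ref{lem-bounded} gives $d_{V_l}(x_{k-1},x_k) \leq K$.

Suppose that $\partial V_i$ and $\partial V_j$ both cut $V_l$.
Their union is a multicurve.
So each step of the sequence
\[
x_{l-1}\mu, \; \ldots, \; x_i\mu, \; \partial V_i, \; \partial V_j, \; x_{j-1}\mu, \; \ldots, \; x_l\mu
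\]
has $d_{V_l}$--length at most $K$.
This contradicts $d_{V_l}(x_{l-1},x_l) = d_{W_l}(1,h_l) > (m+3)K$.
By~\eqref{eq-tri} we deduce that $V_l \perp V_i$ or $V_l \perp V_j$.
In either case $V_l \perp V_i$.

Now $V_i = x_iW_i$.
If $V_i = x_{l-1}W_i$ for some $i < l < j$, then $W_l \perp W_i$, so $h_l$ fixes $W_i$, and so $V_i = x_lW_i$.
By induction $W_l \perp W_i$ for all such $l$, and $V_i = x_{j-1}W_i$.
Hence $W_i \subseteq W_j$, and the sequence is redundant.
\end{proof}

\begin{lemma}
\label{lem-match}
Suppose that $(W_1, \ldots, W_m)$ and $(U_1, \ldots, U_n)$ are irredundant, that $m + n > 0$, and that $f \in G$.
Then there is a constant $s$ with the following property.
Suppose that $h_i \in G_{W_i}$ and $b_j \in G_{U_j}$ satisfy
\begin{equation}
\label{eq-product}
h_1 \cdots h_m = b_1 \cdots b_n f,
\end{equation}
and that $|h_i|_{W_i} > s$ and $|b_j|_{U_j} > s$ for all $i$ and $j$.
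Then $m \geq 1$, and there is $j$ such that $U_j = W_1$ and $U_l \perp W_1$ for all $l < j$.
\end{lemma}

\begin{proof}
Let $K$ bound all $K_{W_i}$, all $K_{U_j}$, and all $d_V(1,f)$.
Using~\eqref{eq-proper}, choose $s$ so that every $d_{W_i}(1,h_i)$ and every $d_{U_j}(1,b_j)$ exceeds $(m+n+3)K$.
Define $x_i$ and $V_i$ as above.
Set $y_j = b_1 \cdots b_j$ and $Y_j = y_{j-1}U_j$.

Project the closed sequence $x_0, \ldots, x_m, y_n, \ldots, y_0$ to $\calC(V_i)$.
The step from $x_{i-1}$ to $x_i$ is so long that some other step has length greater than $K$.
By Lemmas~\ref{lem-bounded} and~\ref{lem-nonnested}, that step joins $y_j$ to $y_{j-1}$ for some $j$, and $V_i \subseteq Y_j$.
In the same way, each $Y_j$ lies in some $V_i$.
So $m \geq 1$, and $V_1 \subseteq Y_j \subseteq V_i$ for some $j$ and $i$.
Lemma~\ref{lem-nonnested} gives $i = 1$.
Thus $Y_j = V_1 = W_1$.

Suppose that $l < j$.
If $\partial W_1 = \partial Y_j$ cuts $Y_l$, then each step of
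\[
y_{l-1}\mu, \; \ldots, \; y_0\mu, \; \partial W_1, \; y_{j-1}\mu, \; \ldots, \; y_l\mu
\]
has $d_{Y_l}$--length at most $K$, which is impossible.
Also $Y_l \not\subseteq Y_j$.
So $Y_l \perp W_1$.
By induction on $l$, we find that $U_l \perp W_1$ and that $y_l$ fixes $W_1$, for all $l < j$.
Finally $U_j = y_{j-1}^{-1}Y_j = W_1$.
\end{proof}

\subsection{Solving equations of bounded length}

Suppose for now that the elements of each $G_W$ have names, which support the following \emph{basic operations}.
The \emph{level} of each operation is $\xi(W)$.
\begin{enumerate}
\item[(O1)]
Name a fixed element of $G_W$, or multiply or invert named elements of $G_W$.
\item[(O2)]
For fixed $V$ and $\sigma \in G$ with $\sigma V \subseteq W$: given a name for $h \in G_V$, name $\sigma h\sigma^{-1} \in G_W$.
\item[(O3)]
For fixed $s$: given a name for $h \in G_W$, either report correctly that $|h|_W > s$, or return a word over $\calA_W$ that equals $h$ in $G$.
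The letters of this word are named, and its length is bounded in terms of $W$ and $s$.
\end{enumerate}

\begin{proposition}
\label{prop-solve}
Fix $f \in G$ and domains $W_1, \ldots, W_m, U_1, \ldots, U_n$ of complexity at most $k$.
There is a procedure that takes named elements $h_i \in G_{W_i}$, decides whether~\eqref{eq-product} has a solution with $b_j \in G_{U_j}$, and if so names one.
The procedure is a finite decision tree of basic operations of level at most $k$.
\end{proposition}

\begin{proof}
Let $n_p$ be the number of entries of complexity $p$ in the two sequences together.
We induct on $(n_k, \ldots, n_0)$ in the lexicographic order, which is a well-order.
Each procedure will perform boundedly many operations of its own and will refer to finitely many earlier procedures.

We may allow fixed elements of $G$ between the factors of~\eqref{eq-product}.
Indeed, the identity $\sigma h = (\sigma h\sigma^{-1})\sigma$ moves them to the right, where they become part of $f$.
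This translates the domains without changing their complexities.
Operation (O2) converts both the inputs and the solutions.

\medskip
\noindent\emph{Case 1.}
Suppose that $(W_1, \ldots, W_m)$ is redundant, as shown by $W_i \subseteq W_j$.
We commute $h_i$ past the intervening factors and multiply it into $h_j$.
This removes $W_i$.

\medskip
\noindent\emph{Case 2.}
Suppose that $(U_1, \ldots, U_n)$ is redundant, as shown by $U_i \subseteq U_j$.
For the same reason, if there is a solution then there is one with $b_i = 1$.
So we remove $U_i$.

\medskip
\noindent\emph{Case 3.}
Suppose that $m \geq 1$, that $U_j = W_1$, and that $U_l \perp W_1$ for all $l < j$.
Then $h_1$ commutes with $b_1, \ldots, b_{j-1}$.
Replacing $b_j$ by $h_1b_j$ is a bijection from the solutions for $h_2 \cdots h_m$ to the solutions for $h_1 \cdots h_m$.
So we remove $W_1$.

\medskip
\noindent\emph{Case 4.}
Suppose that none of these cases holds.
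If $m = n = 0$ then the answer depends only on $f$.
Otherwise take $s$ from Lemma~\ref{lem-match} and apply (O3) to each $h_i$.

If a word is returned for some $h_i$, we substitute it.
Each of its letters is a generator or lies in a subgroup $G_V$ with $\xi(V) < \xi(W_i)$.
Only finitely many sequences of generators and subgroups can occur, and induction applies to each.

If no word is returned, then $|h_i|_{W_i} > s$ for all $i$.
By Lemma~\ref{lem-match}, every solution has $|b_j|_{U_j} \leq s$ for some $j$.
The set $\{b \in G_{U_j} : |b|_{U_j} \leq s\}$ is a finite union of finite products.
Each factor of these is a single generator or a subgroup $G_V$ with $V$ properly contained in $U_j$.
Here we use that $Z_{U_j}$ is a product of subgroups generated by boundary twists.
For each $j$, and each such product, we substitute the product for $b_j$ and apply induction.
If one attempt succeeds, we assemble $b_j$ using (O1) and (O2).
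If none succeeds, there is no solution.
\end{proof}

\begin{corollary}
\label{cor-oracle}
Suppose that $W$ is not an annulus.
A call to a local oracle for $(G_W, Z_W, \calA_W)$ can be answered by boundedly many basic operations, all of level less than $\xi(W)$.
\end{corollary}

\begin{proof}
We name an element of $Z_W$ by a list of names of powers of the boundary twists.
Suppose that we are given a word $w$ over $\calA_W$ of length at most $13\delta$.
For $n = 0, 1, \ldots, \len(w)$ in turn, consider every product of $n$ factors, each a generator or a subgroup $G_V$ with $V \in \calV_W$, followed by the boundary twist subgroups.
Proposition~\ref{prop-solve} decides whether $w$ lies in this product and, if it does, factorises $w$.
The first success gives a geodesic word and an element of $Z_W$.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm-mcg}]
We implement the basic operations by induction on the level.
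For an annulus, a name points to the exponent of the twist, written in binary.
Conjugation preserves this exponent, so all three operations are immediate.

In each of the finitely many $G$--orbits of non-annular domains, choose a representative $X$.
We keep one growing straight-line program over $\calA_X$, with every variable stored alongside its inverse.
Its terminal letters are generators of $G_X$ and names of lower level.

Let $\Theta_X$ be the group of classes having a representative that preserves $X$ and each component of $\partial X$.
It has finite index in the stabiliser of $X$.
Each element of $\Theta_X$ is the product of an element of $G_X$ and a class supported in the complement of $X$.
So it acts on $G_X$ by an inner automorphism.
For $W$ in the orbit of $X$, the set $\{\phi \in G : \phi X = W\}$ is a finite union of cosets $\phi\Theta_X$.
Let $F_W$ be a set of representatives of these cosets.
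A name for $h \in G_W$ points to a tuple of variables of the program for $X$, which represent the elements $\phi^{-1}h\phi$ for $\phi \in F_W$.
We may assume that $\calA_W = \phi_W\calA_X\phi_W^{-1}$ for some $\phi_W \in F_W$.

Operation (O1) is performed in each coordinate, by adding boundedly many variables.

For (O2), fix $\phi \in F_W$ and set $\tau = \phi^{-1}\sigma$.
Then $\tau V \subseteq X$, and we need a variable for $\tau h\tau^{-1}$.
If $\tau V = X$, then $\tau^{-1} \in \psi\Theta_X$ for some $\psi \in F_V$.
So $\tau h\tau^{-1}$ is the conjugate of the stored element $\psi^{-1}h\psi$ by a fixed element of $G_X$.
Otherwise $\tau V = gV'$, for fixed $g \in G_X$ and $V' \in \calV_X$.
An operation of lower level names $g^{-1}\tau h\tau^{-1}g \in G_{V'}$.
This is a letter of $\calA_X$, and we conjugate it by $g$.
In both cases we add boundedly many variables.

For (O3), apply Theorem~\ref{thm-acyl} to the variable for $\phi_W^{-1}h\phi_W$.
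Corollary~\ref{cor-oracle} supplies the oracle, using only operations of lower level.
If the resulting word has more than $7s$ letters, then $|h|_W > s$.
Otherwise we write the word out and append the boundary twists making up the central factor.
We then conjugate its letters by $\phi_W$, again at lower levels.
All programs built by Theorem~\ref{thm-acyl} are now discarded.
In particular, (O3) adds nothing to the program for $X$.

Given a program $\calG$ over the generators of $G$, we apply Theorem~\ref{thm-acyl} to $(G_S, Z_S, \calA_S)$, with the oracle of Corollary~\ref{cor-oracle}.
Since $Z_S = 1$, the word $\eval(\calG)$ is trivial if and only if the returned word is empty.
Each kind of operation refers to only finitely many kinds of lower level.
So only finitely many domains and fixed elements are used, and this is an algorithm.

It remains to bound the running time.
Let $N_k$ be the number of basic operations of level $k < \xi(S)$ in the entire computation.
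The programs of level $k \geq 1$ have $O(N_k)$ variables at all times, with definitions of bounded length.
So one operation of level $k$ takes a number of steps polynomial in $N_k$, if each operation that it calls directly counts as one step.
These calls all have lower level.
Hence there is a polynomial $p$, depending only on $S$, such that
\[
N_k \leq p(|\calG|) + \sum_{k < l < \xi(S)} N_l \, p(N_l),
\]
where $|\calG|$ is the size of the input.
By downward induction, every $N_k$ is polynomial in $|\calG|$.
The exponents stored at level zero have $O(N_0)$ bits.
So the total time is polynomial.
\end{proof}

\section{A hard compressed word problem}

We finish with the lower bound.

\begin{theorem}
\label{thm-hard}
There is a group acting freely and cocompactly on a product of two locally finite trees whose compressed word problem is $\EXPTIME$--complete.
\end{theorem}

\subsection{Tiles}

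Let $A$ and $B$ be disjoint finite sets.
Suppose that for each $(a,b) \in A \times B$ we have one square \emph{tile}, with bottom $a$, left side $b$, top $a' \in A$, and right side $b' \in B$.
The tiles are \emph{four-way deterministic} if the labels on any two adjacent sides determine the tile.
In this case set
\[
\Pi = \langle A \cup B \mid ab' = ba' \mbox{ for each tile} \rangle.
\]
The link of the vertex in the presentation complex is a complete bipartite graph.
So the universal cover is a product of two regular trees; see~\cite{BM00,GM05}.
In particular, distinct generators are distinct in $\Pi$.
The word problem for $\Pi$ is solvable in quadratic time, since $\Pi$ is automatic~\cite{NR98,ECHLPT}.
So its compressed word problem lies in $\EXPTIME$.

Words $u \in A^*$ and $v \in B^*$ are the bottom and left sides of a unique tiled rectangle.
If its top is $u'$ and its right side is $v'$, then $uv' =_\Pi vu'$.

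\subsection{Drawing a diagonal}

Suppose that $0 \leq i < 2^m$, and write $i$ with $m$ binary digits.
Let $c(i)$ be the number whose ternary expansion results from the substitution $0 \mapsto 01$, $1 \mapsto 10$.
Define $\bar{c}(i)$ likewise, using $0 \mapsto 12$, $1 \mapsto 21$.
Both functions are strictly increasing.

\begin{lemma}
\label{lem-diagonal}
Define $\alpha(s,t), \beta(s,t) \in \FF_3$, for $s,t \geq 0$, by $\alpha(s,0) = 1$, $\beta(0,t) = 0$, and
\[
\alpha(s,t+1) = \alpha(s,t) + \beta(s,t), \qquad \beta(s+1,t) = \beta(s,t) - \alpha(s,t).
\]
Then $\alpha(c(i),\bar{c}(j)) \neq 0$ if and only if $i = j$.
\end{lemma}

\begin{proof}
Let $f(x,y)$ and $g(x,y)$ be the generating functions of $\alpha$ and $\beta$.
Then $f = 1/(1-x) + y(f+g)$ and $g = x(g-f)$.
Over $\FF_3$ this gives $f = 1/\Delta$, where $\Delta = 1 - x - y - xy$.
(So the $\alpha(s,t)$ are the Delannoy numbers modulo three.)
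Hence $f(x,y) = \Delta^2f(x^3,y^3)$.
The polynomial $\Delta^2$ has degree two in each variable, and of its nine coefficients only that of $xy$ vanishes.
So $\alpha(s,t) \neq 0$ if and only if there is no ternary place where both $s$ and $t$ have the digit $1$.
For $s = c(i)$ and $t = \bar{c}(j)$, this says that all binary digits of $i$ and $j$ agree.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm-hard}]
Fix a deterministic one-tape machine that decides an $\EXPTIME$--complete language in exponential time.
Encode the contents of a cell, including the head and state if present, by an element of a finite cyclic group $Q$.
The blank is $0$.
Configurations evolve by a local rule $F \colon Q^3 \to Q$ with $F(0,0,0) = 0$.
We let the head vanish after halting.
We arrange that the symbol $1$ occurs in exactly one cell at exactly one time if the machine accepts, and never occurs otherwise.

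Given an input, let $T$ be a power of two, with polynomially many digits, that exceeds the input length and the running time.
Set $N = 8T$, and place the input in the middle of a tape of $N$ cells.
The cells near the ends remain blank.
Let $\iota_0, \ldots, \iota_{N-1}$ be the initial configuration, and set $\iota_j = 0$ for $j \geq N$.
Set $(k_0,k_1,k_2,k_3) = (0, N+1, N, N-1)$.
Define $y_j = 0$ for $j < 0$, and
\begin{equation}
\label{eq-rec}
y_j = \iota_j + F(y_{j-k_1}, y_{j-k_2}, y_{j-k_3}) \quad \mbox{for } j \geq 0.
\end{equation}
Then $y_0y_1y_2\cdots$ is the list of successive configurations.
Define $M$ and $m$ by $M = 2NT = 2^{m-1}$.
The number of $j < M$ with $y_j = 1$ is one if the machine accepts and is zero otherwise.

\medskip
\noindent\emph{Step 1: the tiles.}
Let $A_0$ be the set of triples $(I,\alpha,r)$, with $I \subseteq \{0,1,2,3\}$, $\alpha = (\alpha_0, \ldots, \alpha_3) \in \FF_3^4$, and $r = (r_1,r_2,r_3) \in Q^3$.
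Let $B_0$ be the set of triples $(J,\beta,y)$, with $J \subseteq \{0,1,2,3\}$, $\beta \in \FF_3^4$, and $y \in Q$.
We call $I$ and $J$ the \emph{types}.
A letter is \emph{full} if its type is $\{0,1,2,3\}$.
The top and right sides of a tile copy its bottom and left sides, with the following exceptions.
\begin{itemize}
\item
For each $l \in I \cap J$ we have $\alpha_l' = \alpha_l + \beta_l$ and $\beta_l' = \beta_l - \alpha_l$.
\item
If both letters are full and $\alpha_0 \neq 0$, then $y' = y + F(r)$.
\item
If both letters are full and $\alpha_0 = 0$, then $r_l' = r_l + y$ for each $l \in \{1,2,3\}$ with $\alpha_l \neq 0$.
\end{itemize}
Any two adjacent sides determine the types, and then determine $\alpha$ and $\beta$.
So they determine which rules apply, and hence $r$ and $y$.

We obtain $A$ by adding letters $p_0, p_1, p_2$ to $A_0$, and $B$ by adding a letter $q$ to $B_0$.
In each new tile the right side equals the left side, and the top is the image of the bottom under a permutation.
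A left side $(J,\beta,y)$ exchanges $p_0$ and $p_1$ if $y = 1$, and otherwise fixes them; it always fixes $p_2$.
The left side $q$ exchanges $p_1$ and $p_2$ and fixes all other letters of $A$.
The tiles are four-way deterministic.
The resulting group $\Pi$ depends only on the machine.

\medskip
\noindent\emph{Step 2: the rectangle.}
We define $u \in A_0^*$ and $v \in B_0^*$.
Each has $M$ full letters, numbered from zero.
Before each full letter we insert \emph{padding} letters of types $\{0\}, \{1\}, \{2\}, \{3\}$, in that order.
Their numbers are chosen so that, for each $l$:
\begin{itemize}
\item
the full letter $i$ of $u$ is preceded by exactly $c(i)$ letters whose type contains $l$;
\item
the full letter $j$ of $v$ is preceded by exactly $\bar{c}(j + k_l)$ letters whose type contains $l$.
\end{itemize}
This is possible because $c$ and $\bar{c}$ are strictly increasing and $j + k_l < 2^m$.
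All letters of $u$ have $\alpha = (1,1,1,1)$ and $r = 0$.
All letters of $v$ have $\beta = 0$.
The full letter $j$ of $v$ has $y = \iota_j$, and the padding letters have $y = 0$.

Tile the rectangle with bottom $u$ and left side $v$.
On the rows and columns whose type contains $l$, the coordinates $\alpha_l$ and $\beta_l$ follow Lemma~\ref{lem-diagonal}.
So, where full column $i$ meets full row $j$, we have $\alpha_l \neq 0$ if and only if $i = j + k_l$.

Thus full row $j$ changes its $y$--coordinate only at full column $j$.
Before that column reaches row $j$, it has crossed each existing full row $j - k_l$, for $l = 1,2,3$.
It crossed that row to the right of column $j - k_l$, and copied its final $y$--coordinate into $r_l$.
By~\eqref{eq-rec} and induction, the final $y$--coordinate of full row $j$ is $y_j$.
So the right side $v'$ contains exactly $e$ letters with $y = 1$, where $e = 1$ if the machine accepts and $e = 0$ otherwise.

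\medskip
\noindent\emph{Step 3: compression.}
Let $v_j$ be the full letter $j$ of $v$ together with the padding immediately before it.
For $j \geq 1$ this has $\bar{c}(j+k_l) - \bar{c}(j+k_l-1) - 1$ letters of type $\{l\}$.
That number depends only on the $2$--adic valuation of $j + k_l$.
Repeated squaring gives a program of polynomial size for any single $v_j$.

Consider an interval $[a2^d, (a+1)2^d)$ of indices.
Call it \emph{exceptional} if it contains zero or an index $j$ with $\iota_j \neq 0$.
There are polynomially many exceptional intervals.
In any other interval, and for each $l$, exactly one $j + k_l$ is divisible by $2^d$.
Its position, and all other valuations, depend only on $d$ and $k_l$.
So the product of the $v_j$ over this interval is determined by $d$ and four integers that are at most $m$.
We halve $[0,M)$ recursively, using one variable for each exceptional interval and one for each such five-tuple that occurs.
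This builds a program for $v$ in polynomial time.
The same method builds one for $u$.

\medskip
\noindent\emph{Step 4: the test.}
Let $u' \in A_0^*$ be the top of the rectangle.
Then $v^{-1}u =_\Pi u'(v')^{-1}$, and so
\[
v^{-1}u \, p_0 \, u^{-1}v =_\Pi u'(v')^{-1} p_0 \, v'(u')^{-1} =_\Pi u' p_e (u')^{-1}.
\]
The letter $q$ commutes with $u'$ and with $p_0$.
It does not commute with $p_1$, since $q^{-1}p_1q =_\Pi p_2$.
So the commutator of $q$ with $v^{-1}u \, p_0 \, u^{-1}v$ is trivial if and only if the machine rejects.
By Step~3, we can write down a program for this commutator in polynomial time.
Since $\EXPTIME$ is closed under complement, the theorem follows.
\end{proof}

\end{document}
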